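\documentclass[12pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,esint}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\dive}{div}
\def\R{\mathbb R}
\def\B{\mathbb B}
\numberwithin{equation}{section}

\title[The sharp threshold for finite distortion curves]{Finite distortion curves: the sharp threshold for continuity, differentiability and Lusin's (N) property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be a finite distortion $\omega$-curve on a domain in $\R^n$ with $\exp(\lambda K_f)\in L^1_{loc}$. If $\omega$ has constant coefficients and $\lambda>n$, we prove that $f$ is continuous, differentiable almost everywhere and has Lusin's (N) property. Each conclusion can fail for $\lambda=n$. For general bounded forms the sharp threshold is $n\Lambda(\omega)$, where $\Lambda(\omega)$ measures the small scale oscillation of the comass. We also prove higher integrability with constants independent of the dimension. For the standard volume form in dimension three we obtain the optimal exponents, including the exponent $3K/(K-1)$ for $K$-quasiregular mappings.
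\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega$ be a domain in $\R^n$, $n\geq2$. A mapping $f\in W^{1,1}_{loc}(\Omega,\R^n)$ has \emph{finite distortion} if its Jacobian is locally integrable and $|Df|^n\leq K_f\det Df$ almost everywhere, for some measurable $K_f\colon\Omega\to[1,\infty)$. Here $|\cdot|$ is the operator norm. If $K_f$ is a constant $K$, the mapping is \emph{$K$-quasiregular}. The condition $\exp(\lambda K_f)\in L^1_{loc}$, with any $\lambda>0$, makes a mapping of finite distortion continuous and almost everywhere differentiable, and gives it Lusin's (N) property. See \cite{IKO,KKM2} and the books \cite{HK,IM}.

Pankka \cite{Pa} extended quasiregularity to targets of higher dimension, and Hitruhin and Tsantaris \cite{HT} did the same for finite distortion. An \emph{$n$-volume form} on $\R^m$, $m\geq n$, is a smooth, closed, nowhere vanishing $n$-form $\omega$. Its comass is
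\[
\|\omega\|(y)=\max\{\omega_y(v_1,\dots,v_n)\colon |v_i|\leq1\}.
\]
We call $\omega$ \emph{bounded} if $\|\omega\|$ lies between two positive constants.

\begin{definition}
A map $f\in W^{1,1}_{loc}(\Omega,\R^m)$ is a \emph{finite distortion $\omega$-curve} if $J_f:=\star f^*\omega$ is locally integrable and, for some measurable $K_f\colon\Omega\to[1,\infty)$,
\begin{equation}\label{dist}
(\|\omega\|\circ f)\,|Df|^n\leq K_fJ_f\quad\text{almost everywhere.}
\end{equation}
\end{definition}

For a curve, property (N) means that $\mathcal H^n(f(E))=0$ whenever $|E|=0$.

For curves the size of $\lambda$ matters. Hitruhin and Tsantaris \cite[Theorems 1.4 and 1.5]{HT} obtain the three properties above in two situations. In the first, $\omega$ has constant coefficients and $\lambda$ exceeds an unspecified constant $c_2(n)$. In the second, $\omega=\sum_I\phi_I\,dy_I$ is bounded,
\begin{equation}\label{old}
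\lambda>\frac{n}{c_1(n)}\,\frac{\sup\sum_I|\phi_I|}{\inf\|\omega\|},
\end{equation}
and their condition (D) holds, which asks that a single minor of $Df$ dominates the others near each point where the minors are unbounded. The number $c_1(n)\leq1$ comes from the higher integrability theorem of Faraco, Koskela and Zhong \cite{FKZ}. They also give counterexamples for $n=2$ and $\lambda<2$, which identify the threshold for the form $dy_1\wedge dy_2$.

We determine the threshold in every dimension and remove condition (D). We begin with the examples, which include the endpoint.

\begin{theorem}\label{thmex}
Let $m>n\geq2$ and let $\omega$ be a constant coefficient $n$-volume form on $\R^m$. For each of (a) and (b) below there is a finite distortion $\omega$-curve $f\in W^{1,n}(B,\R^m)$ on a ball $B$, with $\exp(nK_f)\in L^1(B)$, which has that property.
\begin{itemize}
\item[(a)] $f$ is bounded and has no continuous representative.
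\item[(b)] $f$ is continuous and is non-differentiable at every point of a set of positive measure.
\end{itemize}
If $m=2n$ and $\omega=dy_1\wedge\dots\wedge dy_n$, the same is true of the following property.
\begin{itemize}
\item[(c)] $f$ is continuous and does not have Lusin's (N) property.
\end{itemize}
\end{theorem}

Variable coefficients can raise the threshold. For a bounded form put
\[
\Lambda(\omega)=\lim_{\delta\to0}\ \sup_{|y-y'|\leq\delta}\frac{\|\omega\|(y)}{\|\omega\|(y')}.
\]
Then $1\leq\Lambda(\omega)\leq\sup\|\omega\|/\inf\|\omega\|$. We have $\Lambda(\omega)=1$ whenever $\|\omega\|$ is uniformly continuous, for instance when the coefficients are constant or periodic.

\begin{theorem}\label{thmex2}
For all $n\geq2$ and $\Lambda\geq1$ there are a bounded $n$-volume form $\omega$ on $\R^{n+1}$ with $\Lambda(\omega)=\Lambda$ and a finite distortion $\omega$-curve $f\in W^{1,n}(B,\R^{n+1})$ with $\exp(n\Lambda K_f)\in L^1(B)$ which has no continuous representative.
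\end{theorem}

Our main result covers every $\lambda$ above these values.

\begin{theorem}\label{thmmain}
Let $\omega$ be an $n$-volume form on $\R^m$ and let $f\colon\Omega\to\R^m$ be a finite distortion $\omega$-curve with $\exp(\lambda K_f)\in L^1_{loc}(\Omega)$. Assume that either
\begin{itemize}
\item[(i)] $\omega$ is bounded and $\lambda>n\Lambda(\omega)$, or
\item[(ii)] $f$ is locally bounded and $\lambda>n$.
\end{itemize}
Then $f\in W^{1,n}_{loc}(\Omega,\R^m)$, and $f$ has a continuous representative which is differentiable almost everywhere and has Lusin's (N) property.
\end{theorem}

\begin{remark}
The best value of $c_2(n)$ is therefore $n$. Since \eqref{old} implies (i), Theorem \ref{thmmain} contains both results of \cite{HT} quoted above. The area formula \cite[Corollary 1.6]{HT} follows in the same range.
\end{remark}

The proof of property (N) uses the following higher integrability theorem. Set
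\[
\gamma_2=2,\qquad\gamma_3=2\sqrt2,\qquad\gamma_n=\Big(\frac n{n-1}\Big)^n\quad(n\geq4).
\]
Note that $\gamma_n\leq n$ and $\gamma_n<3.2$ for every $n$.

\begin{theorem}\label{thmhigh}
Let $f\colon\Omega\to\R^m$ be a finite distortion $\omega$-curve with $\exp(\lambda K_f)\in L^1_{loc}(\Omega)$ for some $\lambda>0$. Assume that $\omega$ has constant coefficients or that $f$ is continuous. Then
\begin{equation}\label{high}
J_f\log^a(e+J_f)\in L^1_{loc}(\Omega)\quad\text{and}\quad|Df|^n\log^{a-1}(e+|Df|)\in L^1_{loc}(\Omega)
\end{equation}
for all $a<\lambda/\gamma_n$.
\end{theorem}

In \cite{FKZ} for mappings, and in \cite[Theorem 1.8]{HT} for constant forms and curves in $W^{1,n}_{loc}$, the range is $a<c\lambda$ with an unspecified dimensional constant $c$. For planar mappings the optimal range $a<\lambda$ is due to Astala, Gill, Rohde and Saksman \cite{AGRS}. We do not know whether $\gamma_n$ can always be replaced by $1$. We can prove this for the standard form in dimension three.

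\begin{theorem}\label{thmthree}
Let $n=3$, $m\geq3$ and $\omega=dy_1\wedge dy_2\wedge dy_3$. Let $f$ be a finite distortion $\omega$-curve, for example a mapping of finite distortion in $\R^3$.
\begin{itemize}
\item[(a)] If $\exp(\lambda K_f)\in L^1_{loc}$ with $\lambda>0$, then \eqref{high} holds for all $a<\lambda$.
\item[(b)] If $K_f$ is a constant $K>1$, then $f\in W^{1,p}_{loc}$ for all $p<3K/(K-1)$.
\end{itemize}
Both statements fail at the endpoint.
\end{theorem}

The exponent $nK/(K-1)$ is the conjectured one for $K$-quasiregular mappings in $\R^n$, see \cite{IM}. Astala \cite{As} established it for $n=2$, and results in even dimensions are announced in \cite{AA}. We are not aware of an earlier proof in an odd dimension.

Finally, we obtain the optimal modulus of continuity; compare \cite[Theorem 1.9]{HT}.

\begin{theorem}\label{thmmod}
Let $\omega$ have constant coefficients and let $f$ be a finite distortion $\omega$-curve with $\exp(\lambda K_f)\in L^1_{loc}(\Omega)$, $\lambda>n$. On each compact subset of $\Omega$ the continuous representative satisfies
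\[
|f(x)-f(y)|\leq C\log^{1-\lambda/n}\frac1{|x-y|},\qquad0<|x-y|\leq\tfrac12 .
\]
The exponent cannot be improved.
\end{theorem}

In \cite{HT} all three properties are deduced from \eqref{high} with $a>n$. To reach the threshold in that way one would need the optimal higher integrability, so we argue differently. Continuity comes from Morrey's isoperimetric method, used for exponentially integrable distortion by Onninen and Zhong \cite{OZ} and for quasiregular curves by Onninen and Pankka \cite{OP}. Like Ikonen \cite{Ik}, we take the sharp constant from Almgren's inequality. For property (N), an argument of Mal\'y and Martio \cite{MM} leaves only sets of small box dimension. We treat these with the ball construction of Jerrard \cite{Je} and Sandier \cite{Sa}, which Henao and Serfaty \cite{HS} combined with isoperimetry in the study of cavitation.

Theorems \ref{thmhigh} and \ref{thmthree} build on the recent proof of Iwaniec's conjecture on the Beurling--Ahlfors transform \cite{AA}. There a scalar function is projected in $L^2$ onto the $1$-Lipschitz functions, and translation invariance gives a one-sided integral inequality. We prove a vector valued version of that device by penalization and combine it with null Lagrangians of degree $n$.

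Section \ref{prelim} collects preliminary lemmas. Theorems \ref{thmhigh} and \ref{thmthree} are proved in Section \ref{sechigh}, and Theorems \ref{thmmain} and \ref{thmmod} in Section \ref{secmain}. Section \ref{secex} contains the examples, including those for the sharpness claims in Theorems \ref{thmthree} and \ref{thmmod}.

\section{Preliminaries on Sobolev maps and the isoperimetric inequality}\label{prelim}

We write $K=K_f$ and $J=J_f$, and $\B$ is the open unit ball of $\R^n$. Suppose that $\|\omega\|\circ f\geq c>0$ and $e^{\lambda K}\in L^1_{loc}$. At each point either $|Df|^n\leq e^{\lambda K}$ or $K\leq\frac n\lambda\log|Df|$. Hence \eqref{dist} gives
\[
\frac{|Df|^n}{\log(e+|Df|)}\leq e^{\lambda K}+\frac n{c\lambda}J\in L^1_{loc}.
\]
In particular $f\in W^{1,p}_{loc}$ for all $p<n$ and $f\in L^q_{loc}$ for all $q<\infty$. The following standard lemma therefore applies to $F=\eta f$ for every $\eta\in C_0^\infty(\Omega)$.

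\begin{lemma}\label{approx}
Let $F\in W^{1,1}(\R^n,\R^m)$ have compact support and suppose that $|DF|^n/\log(e+|DF|)\in L^1$. Then there are compactly supported Lipschitz maps $F_j$ and sets $E_j$ such that $F_j=F$ and $DF_j=DF$ almost everywhere outside $E_j$, and
\[
|E_j|\to0,\qquad\int_{E_j}|DF_j|^n\to0.
\]
\end{lemma}

\begin{proof}
Let $E(t)$ be the bounded set on which the Hardy--Littlewood maximal function of $|DF|$ exceeds $t$. Outside $E(t)$ and a null set, $F$ is $Ct$-Lipschitz, and we extend it from there to a $Ct$-Lipschitz map on $\R^n$. The weak type estimate $t|E(t)|\leq C\int_{\{|DF|>t/2\}}|DF|$ and Fubini's theorem give
\[
\int_2^\infty t^n|E(t)|\,\frac{dt}{t\log t}<\infty .
\]
So $t_j^n|E(t_j)|\to0$ for some $t_j\to\infty$, and we take $E_j=E(t_j)$.
\end{proof}

Almgren's theorem \cite[Theorem 10]{Al} says that every compactly supported integral $(n-1)$-cycle $T$ in $\R^m$ bounds an integral current $Q$ whose mass satisfies
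\[
\mathbf M(Q)\leq|\B|\big(\mathbf M(T)/\mathcal H^{n-1}(\partial\B)\big)^{n/(n-1)}.
\]
We use it in the following form, where $D_T$ is the tangential differential.

\begin{lemma}\label{almgren}
Let $B\subset\R^n$ be a ball, let $h\colon\overline B\to\R^m$ be Lipschitz and let $V\supset h(\partial B)$ be compact and convex. Then every smooth closed $n$-form $\omega$ on $\R^m$ satisfies
\[
\fint_B\star h^*\omega\leq\max_V\|\omega\|\Big(\fint_{\partial B}|D_Th|^{n-1}\Big)^{n/(n-1)}.
\]
\end{lemma}

\begin{proof}
The cycle $T=h_\#[\partial B]$ has mass at most $\int_{\partial B}|D_Th|^{n-1}$. Push Almgren's filling forward by the nearest point projection onto $V$. This gives a filling $Q$ of $T$, supported in $V$, with no larger mass. Since $\omega$ is exact, $\int_Bh^*\omega=Q(\omega)\leq\mathbf M(Q)\max_V\|\omega\|$.
\end{proof}

The next lemma is a variant of a result of Mal\'y and Martio \cite{MM}. We give the proof because we assume the H\"older bound only along a sequence of radii.

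\begin{lemma}\label{malymartio}
Let $f\in W^{1,n}(\Omega,\R^m)$ be continuous and let $\alpha>0$. Let $E\subset\Omega$ be a null set such that each $x\in E$ satisfies $\osc_{B(x,r)}f\leq r^\alpha$ for arbitrarily small $r$. Then $\mathcal H^n(f(E))=0$.
\end{lemma}

\begin{proof}
Only countably many fibres of $f$ have positive measure, so we may assume that $E$ meets none of them. Let $U$ be open with $E\subset U\subset\Omega$. Fix $x\in E$ and put $u=|f-f(x)|$, $B_k=B(x,2^{-k})$ and $\theta=2^{-\alpha/2}$. For large $k$ let $\rho_k$ be a median of $u$ on $B_k$. Then $\rho_k>0$ and $\rho_k\to0$.

We have $\rho_{k+1}\leq\theta\rho_k$ for infinitely many $k$, since otherwise $\osc_{B(x,r)}f\geq cr^{\alpha/2}$ for all small $r$. For such $k$ the function $\min\{\max\{u,\theta\rho_k\},\rho_k\}$ equals $\rho_k$ on at least half of $B_k$ and $\theta\rho_k$ on at least half of $B_{k+1}$. Once $B_k\subset U$, the Poincar\'e inequality gives
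\[
\rho_k^n\leq C(n,\alpha)\int_{U\cap f^{-1}(B(f(x),\rho_k))}|Df|^n .
\]
The $5r$-covering theorem in $\R^m$ now yields $\mathcal H^n(f(E))\leq C\int_U|Df|^n$. Let $|U|\to0$.
\end{proof}

\section{Higher integrability of finite distortion curves}\label{sechigh}

For $m\times n$ matrices we write
\[
A:G=\operatorname{tr}(A^TG),\qquad\langle A,G\rangle=\tfrac1nA:G,\qquad|A|_2=\langle A,A\rangle^{1/2}.
\]
Thus $|A|_2\leq|A|\leq\sqrt n\,|A|_2$. The first lemma is our substitute for the scalar projection lemma of \cite{AA}. Sobolev regularity of the stress, which its proof uses, is a known feature of degenerate convex problems; compare \cite{CM}.

\begin{lemma}[Truncation]\label{trunc}
Let $\mathbb T=\R^n/\ell\mathbb Z^n$, let $F\colon\mathbb T\to\R^m$ be Lipschitz and let $\varepsilon>0$. There is $g\in W^{1,n}(\mathbb T,\R^m)$ such that
\begin{itemize}
\item[(a)] $\int(|Dg|_2-1)_+^n\leq\varepsilon\int|F|^2$;
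\item[(b)] $\int\langle DF-Dg,Dg\rangle\geq0$;
\item[(c)] $Dg=DF$ almost everywhere on $\{|Dg|_2\leq1\}$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $W(G)=(|G|_2-1)_+^n$. Let $g$ minimize the convex coercive functional $\int\varepsilon|g-F|^2+W(Dg)$ on $W^{1,n}(\mathbb T,\R^m)$. Comparison with the zero map gives (a). The stress $\sigma=DW(Dg)$ lies in $L^{n/(n-1)}$ and satisfies
\begin{equation}\label{EL}
\dive\sigma=2\varepsilon(g-F)
\end{equation}
weakly. Let $\delta_h$ be the difference quotient with step $h$ in the direction $e_i$. Testing \eqref{EL} with $\delta_{-h}\delta_hg$ gives
\begin{equation}\label{dq}
\int\delta_h\sigma:\delta_hDg=2\varepsilon\int\delta_h(F-g)\cdot\delta_hg .
\end{equation}
The integrand on the left is non-negative because $W$ is convex. Letting $h\to0$ and summing over $i$ proves (b).

The function $W$ is $C^1$, and it is smooth away from the sphere $|G|_2=1$. Integrating its Hessian along a segment gives $DW(G)-DW(H)=Q(G-H)$, where $Q$ is a symmetric positive semidefinite operator of norm at most $C(|G|+|H|)^{n-2}$. Consequently
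\[
|\delta_h\sigma|^2\leq C\big(|Dg|+|Dg(\cdot+he_i)|\big)^{n-2}\,\delta_h\sigma:\delta_hDg .
\]
The right side of \eqref{dq} is bounded as $h\to0$. By H\"older's inequality $\delta_h\sigma$ is bounded in $L^{n/(n-1)}$, so $\sigma\in W^{1,n/(n-1)}$.

The derivatives of a Sobolev function vanish almost everywhere on its zero set. On $\{|Dg|_2\leq1\}$ we have $\sigma=0$, so $g=F$ almost everywhere on this set by \eqref{EL}. The same fact applied to $g-F$ gives (c).
\end{proof}

Call a pair of matrices $(A,G)$ \emph{admissible} if $|G|_2=1$, or if $G=A$ and $|A|_2\leq1$.

\begin{lemma}\label{principle}
Let $\Psi(A,G)=N(A,G)+\kappa\langle A-G,G\rangle$, where $\kappa\geq0$ and $N$ is a linear combination of the $n\times n$ minors of the $2m\times n$ matrix formed by $A$ and $G$. Let $L$ be a Borel function such that $|L(A)|\leq C|A|^n$, and such that $\Psi(A,G)\leq L(A)$ for all admissible pairs. If $F$ is as in Lemma \ref{approx} and $L(DF)\in L^1$, then
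\[
\int_{\R^n}L(DF)\geq0.
\]
\end{lemma}

\begin{proof}
Lemma \ref{approx} gives $\int L(DF_j)\to\int L(DF)$. We may therefore assume that $F$ is Lipschitz, and regard it as a map on a large torus. Take $g$ from Lemma \ref{trunc}. Minors of the differential of a periodic $W^{1,n}$ map have integral zero, so $\int\Psi(DF,Dg)\geq0$ by (b).

Put $G=Dg/\max\{1,|Dg|_2\}$. By (c) the pair $(DF,G)$ is admissible almost everywhere. By (a), $Dg-G\to0$ in $L^n$ as $\varepsilon\to0$. Since $DF$ and $G$ are bounded and $\Psi$ is a polynomial of degree at most $n$,
\[
\int L(DF)\geq\int\Psi(DF,G)=\int\Psi(DF,Dg)+o(1)\geq o(1).\qedhere
\]
\end{proof}

The optimal results in dimension three rest on the following inequality.

\begin{lemma}\label{algebra}
Let $A,G$ be $3\times3$ matrices with $|A|\leq1$ and $G:G=3$. Then $|G+\cof G|\leq2$ and
\[
A:(G+\cof G)\leq3+\det G+2|\det A|.
\]
\end{lemma}

\begin{proof}
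After multiplying on both sides by rotations, $G=\operatorname{diag}(g_1,g_2,g_3)$ with real $g_i$ and $\sum g_i^2=3$. In particular $|\det G|\leq1$. The matrix $G+\cof G$ is diagonal with entries $m_i=g_i+g_jg_k$, where $\{i,j,k\}=\{1,2,3\}$, and
\[
|m_i|\leq|g_i|+\tfrac12(3-g_i^2)\leq2.
\]

We claim that $|m_i|+|m_j|\leq3+\det G$ for $i\neq j$. Changing the signs of two of the $g_i$ changes the signs of the corresponding $m_i$ and preserves $\det G$. So it suffices to prove that
\[
\Delta:=3+g_1g_2g_3-(g_1+g_2)(1+g_3)\geq0 .
\]
If $g_3<-1$, this holds because $|g_1+g_2|\leq2$ and $|1+g_3|\leq1$. The cases $|g_3|\leq1$ and $g_3>1$ follow, respectively, from the identities
\begin{align*}
2\Delta&=\sum_i(g_i-1)^2+2g_3(g_1-1)(g_2-1),\\
2g_3\Delta&=\big(g_3(g_1+g_2)-1-g_3\big)^2+(g_3-1)^2(g_3^2+2g_3-1),
\end{align*}
both valid when $\sum g_i^2=3$. This proves the claim.

By von Neumann's trace inequality, $A:(G+\cof G)-2|\det A|$ is at most $\sum a_i|m_i|-2a_1a_2a_3$, where $a_i\in[0,1]$ are the singular values of $A$ in some order. This expression is affine in each $a_i$, so its maximum over $[0,1]^3$ is attained at a vertex. Since each $|m_i|\leq2$, its value at any vertex is at most $\max_{i\neq j}(|m_i|+|m_j|)$.
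\end{proof}

Let $\chi(t)=nt$ for $0\leq t\leq4$ and $\chi(t)=0$ for $t>4$, and define
\[
\psi(t)=\begin{cases}t(\sqrt2-t)_+,&n=2,\\ t(1-t^2/2)_+,&n=3,\\ t^{n-1}(n-(n-1)t)_+,&n\geq4.\end{cases}
\]
Direct integration gives
\begin{equation}\label{gamma}
n\int_0^\infty\psi(t)\,\frac{dt}t=\gamma_n .
\end{equation}

\begin{lemma}[Level set inequalities]\label{level}
Let $\omega$ have constant coefficients and comass $1$. Let $F$ be as in Lemma \ref{approx}, with $J_F=\star F^*\omega\in L^1$, and put $b=|DF|$. Then for every $s>0$,
\begin{equation}\label{lev}
\int_{\{b>s\}}J_F\leq\int_{\{b>0\}}\big(b^n\psi(s/b)+|J_F|\chi(s/b)\big).
\end{equation}
If $m=n=3$ and $J_F=\det DF$, then
\begin{equation}\label{lev3}
\int_{\{b>s\}}\Big(J_F-\frac{s^2}{b^2}|J_F|\Big)\leq2s^2\int(b-s)_++\int_{\{s/4\leq b\leq s\}}(|J_F|-J_F).
\end{equation}
In that case \eqref{lev} therefore also holds with $\psi(t)=2t^2(1-t)_+$, for which the left side of \eqref{gamma} equals $1$.
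\end{lemma}

\begin{proof}
Replacing $F$ by $F/s$, we may assume that $s=1$. In this proof we write $b=|A|$ and $J=\omega(A):=\omega(Ae_1,\dots,Ae_n)$ for a matrix $A$. To prove \eqref{lev} we apply Lemma \ref{principle} with
\[
L(A)=-J\,\mathbf 1_{\{b>1\}}+b^n\psi(1/b)+|J|\chi(1/b),\qquad L(0)=0.
\]
Here $L(DF)\in L^1$ because $|L(A)|\leq C(|J|+b^{n-1})$.

Each $\Psi$ below vanishes when $G=A$. Also $L(A)\geq0$ when $|A|_2\leq1$, because then $b\leq\sqrt n$. So we only need to consider $|G|_2=1$, and it suffices to show that
\begin{equation}\label{goal}
\Psi\leq0\ \text{ if }b<\tfrac14,\qquad\Psi\leq-J+b^n\psi(1/b)+|J|/b\ \text{ if }b\geq\tfrac14 .
\end{equation}

For $n\geq4$ take $\Psi=\omega(G)-\omega(A)+n\langle A-G,G\rangle$. We have $\omega(G)\leq\prod|Ge_i|\leq|G|_2^n=1$. Hence $\Psi\leq-J+nb-(n-1)$, which gives \eqref{goal}.

For $n=2,3$ let $A^*$ be the matrix whose $i$th column represents the functional $v\mapsto\omega(Ae_1,\dots,v,\dots,Ae_n)$, with $v$ in the $i$th place. Then $|A^*|_2\leq b^{n-1}$ and $\langle A^*,A\rangle=J$. Take $\Psi=\langle A^*,G-A\rangle+\langle A-G,G\rangle$. Then $\Psi\leq|A^*+A|_2-1-J$, which is negative for $b<1/4$. For $b\geq1/4$ we use
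\[
|A^*+A|_2\leq\sqrt{b^{2n-2}+b^2+2|J|}\leq\sqrt{b^{2n-2}+b^2}+|J|/b .
\]
The last root is $\sqrt2\,b$ for $n=2$ and at most $b^2+\frac12$ for $n=3$. This gives \eqref{goal}.

To prove \eqref{lev3} take
\[
\Psi=\tfrac12(A:\cof G-\det G)-\det A+\tfrac32\langle A-G,G\rangle
\]
and
\[
L(A)=\begin{cases}2(b-1)+|J|/b^2-J,&b>1,\\ |J|-J,&\frac14\leq b\leq1,\\ 0,&b<\frac14.\end{cases}
\]
Suppose that $G=A$ and $|A|_2\leq1$. Then $\Psi=0$. Also $L(A)\geq0$, since $|J|\leq1$ and $1-b^{-2}\leq2(b-1)$ for $b>1$. Suppose next that $|G|_2=1$, so that
\[
2\Psi=A:(G+\cof G)-(3+\det G)-2J .
\]
We use Lemma \ref{algebra}. For $b<1/4$ it gives $2\Psi\leq6b-2+2b^3<0$. For $b\leq1$ it gives $\Psi\leq|J|-J$. For $b>1$ we apply it to $A/b$ and get
\[
2\Psi\leq(b-1)(3+\det G)+2|J|/b^2-2J\leq2L(A).
\]
Lemma \ref{principle} now gives \eqref{lev3}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmhigh}]
Assume first that $\omega$ has constant coefficients, and normalize its comass to be $1$. Fix $a>0$ and $\lambda'$ with $a\gamma_n<\lambda'<\lambda$. Let $\eta\in C_0^\infty(\Omega)$, $0\leq\eta\leq1$, and put $F=\eta f$, $b=|DF|$ and $j=\eta^nJ\geq0$. The function
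\[
R=(\eta|Df|+|f||\nabla\eta|)^n-(\eta|Df|)^n+e^{\lambda'K}\mathbf 1_{\operatorname{spt}\eta}
\]
belongs to $L^q$ for some $q>1$. Multilinearity gives $|J_F-j|\leq R$. Moreover $b^n\leq Kj+R$, and at each point either $b^n\leq e^{\lambda'K}$ or $K\leq\frac n{\lambda'}\log b$. Hence, with $u=\log b$,
\[
b^n\leq\frac n{\lambda'}\,u_+\,j+R .
\]
By the inequalities of H\"older and Chebyshev, $\int_{\{4b\geq s\}}R\leq Cs^{-\delta}$ for some $\delta>0$. Thus \eqref{lev} with $s=e^t$ gives
\begin{equation}\label{tail}
\int_{\{u>t\}}j\leq\int_{\{b>0\}}j\Big(\frac n{\lambda'}u_+\psi(e^{t-u})+\chi(e^{t-u})\Big)+Ce^{-\delta t}.
\end{equation}

For $\varepsilon>0$ consider the bounded increasing weight $V(t)=t^a/(1+\varepsilon t^a)$, $t\geq1$. It satisfies $tV'\leq aV$ and $|V''/V'|\leq(a+1)/t$. Therefore, for $t,u\geq1$,
\[
\frac{V'(t)}{V'(u)}\leq\max\Big\{\frac tu,\frac ut\Big\}^{a+1}\leq(1+|t-u|)^{a+1}.
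\]
The functions $\psi(e^v)$ and $\chi(e^v)$ vanish for $v>\log4$ and decay exponentially as $v\to-\infty$. Dominated convergence and \eqref{gamma} give
\[
\int_1^\infty V'(t)\Big(\frac n{\lambda'}u\,\psi(e^{t-u})+\chi(e^{t-u})\Big)dt\leq\Big(\frac{a\gamma_n}{\lambda'}+o(1)\Big)V(u)
\]
as $u\to\infty$, uniformly in $\varepsilon$. Choose $\theta<1$ and $u_0>1$ so that the right side is at most $\theta V(u)$ for $u>u_0$. Multiply \eqref{tail} by $V'(t)$ and integrate over $t\geq1$. Since $j\in L^1$, we obtain
\[
\int_{\{u>u_0\}}jV(u)\leq\theta\int_{\{u>u_0\}}jV(u)+C
\]
with $C$ independent of $\varepsilon$. The integral is finite, so it can be absorbed. Letting $\varepsilon\to0$ gives $ju_+^a\in L^1$. Since $J\leq|Df|^n$, the first assertion in \eqref{high} follows.

The first assertion implies the second. On the set where $|Df|^n\leq e^{\lambda'K}$, the function $|Df|^n$ is locally in $L^{\lambda/\lambda'}$. Elsewhere $|Df|^n\leq CJ\log|Df|$, and hence
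\[
|Df|^n\log^{a-1}(e+|Df|)\leq CJ\log^a(e+|Df|)\leq CJ\log^a(e+J).
\]

Now let $\omega$ be arbitrary and $f$ continuous. Fix $x_0\in\Omega$, put $y_0=f(x_0)$ and normalize so that $\|\omega\|(y_0)=1$. The homotopy formula centred at $y_0$ gives
\[
\omega=\omega_{y_0}+\sum_{|I|=n-1}d\tau_I\wedge dy_I
\]
with smooth functions $\tau_I=O(|y-y_0|^2)$. Introduce new coordinates $z_I$ and set
\[
\Phi(y)=\big(y,(\tau_I(y)/\varepsilon)_I\big),\qquad\omega'=\omega_{y_0}+\varepsilon\sum_Idz_I\wedge dy_I .
\]
The form $\omega'$ has constant coefficients, and
\[
\Phi^*\omega'=\omega,\qquad\|\omega'\|\leq1+C\varepsilon,\qquad|D\Phi(y_0)|=1.
\]
So near $x_0$ the map $\Phi\circ f$ is an $\omega'$-curve with distortion $(1+C'\varepsilon)K$. It has the same $J$ as $f$, and $|D(\Phi\circ f)|\geq|Df|$. Since $\gamma_n$ does not depend on the target dimension, the first case with $\varepsilon$ small completes the proof.
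\end{proof}

\begin{proof}[Proof of Theorem \ref{thmthree}]
The map $(f_1,f_2,f_3)$ has Jacobian $J$ and satisfies the distortion inequality with the same $K$. In both parts the integrability of $Df$ follows from that of $J$. So we may assume that $m=3$. Part (a) is then the preceding proof with $\psi(t)=2t^2(1-t)_+$.

For (b), recall that quasiregular mappings are locally bounded. Thus $F=\eta f$ satisfies $DF=\eta Df+O(1)$. Given $K'>K$, it follows that $b^3\leq K'J_F$ wherever $b=|DF|$ is large enough. For large $s$, inequality \eqref{lev3} therefore gives
\[
\int_{\{b>s\}}(b^3-s^2b)\leq2K's^2\int(b-s)_+ .
\]
Put
\[
M(s)=\int_{\{b>s\}}(b^3-3s^2b+2s^3)=\int(b-s)_+^2(b+2s).
\]
Then $M'(s)=-6s\int(b-s)_+$, and the inequality becomes $3M\leq-(K'-1)sM'$. Hence $M(s)\leq Cs^{-3/(K'-1)}$. Since $M(s)\geq4s^3|\{b>2s\}|$, we get $b\in L^p$ for $1\leq p<3K'/(K'-1)$. Let $K'\to K$.
\end{proof}

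\section{Proofs of Theorems \ref{thmmain} and \ref{thmmod}}\label{secmain}

Let $f$ be as in Theorem \ref{thmmain} and put $\mu(E)=\int_EJ$. In case (i) let $Y=\R^m$. In case (ii) we shrink $\Omega$ and let $Y$ be a closed ball about the origin containing the image of $f$. In both cases $\|\omega\|$ lies between positive constants on $Y$, and there are $\beta\in(n,\lambda]$ and $\delta>0$ such that
\begin{equation}\label{beta}
\|\omega\|(y)\leq\frac\lambda\beta\|\omega\|(y')\quad\text{for }y,y'\in Y,\ |y-y'|\leq\delta .
\end{equation}
For constant coefficient forms we take $\beta=\lambda$.

\begin{lemma}\label{sphere}
There is $\varepsilon_0>0$, depending only on $n$, $m$, $\delta$ and $\inf_Y\|\omega\|$, with the following property. For every $x$ and almost every $r$ such that $B=B(x,r)\subset\subset\Omega$ and $\mu(B)\leq\varepsilon_0$,
\begin{equation}\label{ode}
n\beta\,\mu(B)\leq\Big(2n+\log\fint_{\partial B}e^{\lambda K}\Big)\,r\int_{\partial B}J .
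\end{equation}
\end{lemma}

\begin{proof}
Let $p=n-\frac12$. We first show that
\begin{equation}\label{iso}
\fint_BJ\leq\frac\lambda\beta\Big(\fint_{\partial B}(KJ)^{p/n}\Big)^{n/p}.
\end{equation}
Fix $B(x,r_0)\subset\subset\Omega$. Apply Lemma \ref{approx} to $\eta f$, where $0\leq\eta\leq1$ and $\eta=1$ on this ball. After composing with the nearest point projection, we may assume that the maps $F_j$ take values in $Y$. For $r<r_0$,
\[
\int_B|\star F_j^*\omega-J|\leq\int_{B\cap E_j}\big(\sup_Y\|\omega\|\,|DF_j|^n+J\big)\to0 .
\]
Also $F_j\to f$ in $W^{1,p}(B(x,r_0))$. Along a subsequence, $F_j\to f$ in $W^{1,p}(\partial B)$ for almost every $r$. Since $p>n-1$, we may take $f|_{\partial B}$ to be continuous, and the convergence on $\partial B$ is uniform.

Suppose that $\operatorname{diam}f(\partial B)\leq\delta/4$. Choose $y\in f(\partial B)$ and let $V=Y\cap\overline B(y,\delta/2)$. This set contains $F_j(\partial B)$ for large $j$. Lemma \ref{almgren} and H\"older's inequality give, in the limit,
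\[
\fint_BJ\leq\max_V\|\omega\|\Big(\fint_{\partial B}|Df|^p\Big)^{n/p}.
\]
Now \eqref{iso} follows from \eqref{beta} and \eqref{dist}.

If instead $\operatorname{diam}f(\partial B)>\delta/4$, Morrey's inequality on the sphere and \eqref{dist} give
\[
|B|\Big(\fint_{\partial B}(KJ)^{p/n}\Big)^{n/p}\geq c(n,m)\,\delta^n\inf_Y\|\omega\|=:\varepsilon_0 .
\]
So \eqref{iso} holds in this case as well.

Put $q=2n-1$, so that $n/p=1+1/q$. H\"older's inequality and \eqref{iso} give
\[
\beta\fint_BJ\leq\Big(\fint_{\partial B}(\lambda K)^q\Big)^{1/q}\fint_{\partial B}J .
\]
The function $\exp(t^{1/q})$ is convex for $t\geq q^q$. Jensen's inequality for $(q+\lambda K)^q$ therefore bounds the first factor on the right by $q+\log\fint_{\partial B}e^{\lambda K}$. This proves \eqref{ode}.
\end{proof}

Translations and dilations of the domain preserve \eqref{dist} and the $\mu$-measure of corresponding sets. After rescaling a small ball about any given point, we may thus assume that
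\begin{equation}\label{norm}
\B\subset\subset\Omega,\qquad\mu(\B)\leq\varepsilon_0,\qquad\int_\B e^{\lambda K}\leq I<\infty .
\end{equation}
In the next two lemmas, $C$ depends only on $n,m,\lambda,\beta,\inf_Y\|\omega\|$ and $I$.

\begin{lemma}[Decay on unions of balls]\label{decay}
Assume \eqref{norm}. If $x_1,\dots,x_N\in\frac12\B$ and $0<Nr\leq R\leq\frac14$, then
\[
\mu\Big(\bigcup_iB(x_i,r)\Big)\leq C\Big(\frac{\log(N/R)}{\log(1/r)}\Big)^\beta\mu\Big(\bigcup_iB(x_i,2R)\Big).
\]
\end{lemma}

\begin{proof}
Put $L=\log(1/r)$ and $T=\log(R/(Nr))$. Then $L-T=\log(N/R)>1$.

We run the ball construction of \cite{Je,Sa}, starting from the closed balls $\overline B(x_i,r)$. Whenever two balls meet, we replace them by a ball which contains both and whose radius is the sum of their radii. While the balls are disjoint, we keep their centres fixed and let each radius $\rho$ grow according to $\rho'=\rho$.

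There are fewer than $N$ mergers. At each time $t\in[0,T]$ we have a family of disjoint balls whose radii are at least $re^t$ and add up to $Nre^t$. Each ball contains some $x_i$. Their union $U_t$ increases with $t$, and $U_T\subset\bigcup_i\overline B(x_i,2R)\subset\B$.

Let $M(t)=\mu(U_t)$ and $S(t)=\int_{U_t}e^{\lambda K}$. We may assume that $M(0)>0$. For almost every $t$, summing over the current balls $B$ with radii $\rho_B$,
\[
M'(t)=\sum_B\rho_B\int_{\partial B}J,\qquad S'(t)=\sum_B\rho_B\int_{\partial B}e^{\lambda K}.
\]
In particular $\fint_{\partial B}e^{\lambda K}\leq C(n)S'(t)e^{n(L-t)}$ for each $B$. Summing \eqref{ode} over the balls gives $\beta M\leq(L-t+\phi)M'$, where $\phi=C(n)+S'\geq0$. Hence
\[
\frac{M'}M\geq\frac\beta{L-t}-\frac{\beta\phi}{(L-t)^2}.
\]
Since $L-T>1$ and $\int_0^TS'\leq I$, the last term has integral at most $\beta(C(n)+I)$ over $[0,T]$. As $\log M$ is non-decreasing, integration gives
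\[
M(0)\leq C\Big(\frac{L-T}L\Big)^\beta M(T).\qedhere
\]
\end{proof}

\begin{lemma}\label{osc}
Assume \eqref{norm}. For $z\in\frac14\B$ and $0<r\leq\frac1{16}$, the essential oscillation of $f$ satisfies
\begin{equation}\label{osceq}
\osc_{B(z,r)}f\leq C\log(1/r)\,\mu(B(z,3r))^{1/n}\leq C\log^{1-\beta/n}(1/r)\,\mu(\B)^{1/n}.
\end{equation}
\end{lemma}

\begin{proof}
The second inequality follows from Lemma \ref{decay} with $N=1$ and $R=\frac14$.

For the first, let $D\subset\B$ be a ball of radius $\rho\leq\frac18$, or an annulus with radii $e^{-2}\rho$ and $\rho$. Write $f_D$ for the mean of $f$ on $D$. Jensen's inequality gives $\fint_DK\leq C\log(1/\rho)$. By the Poincar\'e inequality, \eqref{dist} and H\"older's inequality,
\begin{equation}\label{poinc}
\fint_D|f-f_D|\leq C\rho\Big(\fint_DK\Big)^{1/n}\Big(\fint_DJ\Big)^{1/n}\leq C\big(\mu(D)\log(1/\rho)\big)^{1/n}.
\end{equation}

Let $x\in B(z,r)$ be a Lebesgue point of $f$ and put $L=\log(1/r)$. For $i\geq0$ let $D_i$ be the annulus about $x$ with radii $e^{-L-i-2}$ and $e^{-L-i}$. Consecutive annuli share a fixed proportion of their volume, so \eqref{poinc} gives
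\[
|f(x)-f_{D_0}|\leq C\sum_{i\geq0}\big((L+i)\mu(D_i)\big)^{1/n}.
\]
For $l\geq0$ consider the indices with $2^lL\leq L+i<2^{l+1}L$. There are at most $2^{l+1}L$ of them. The corresponding annuli lie in $B(x,e^{-2^lL})$ and cover no point more than twice. By H\"older's inequality and Lemma \ref{decay} with $N=1$ and $R=r$, these indices contribute at most
\[
C2^lL\,\mu\big(B(x,e^{-2^lL})\big)^{1/n}\leq C2^{l(1-\beta/n)}L\,\mu(B(x,2r))^{1/n}.
\]
Since $\beta>n$, summing over $l$ gives $|f(x)-f_{D_0}|\leq CL\,\mu(B(z,3r))^{1/n}$. By \eqref{poinc} the same bound holds for $|f_{D_0}-f_{B(z,2r)}|$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmmain}]
Lemma \ref{osc} shows that $f$ has a continuous representative, which we now fix. Since $\lambda>n\geq\gamma_n$, Theorem \ref{thmhigh} with $a=1$ gives $f\in W^{1,n}_{loc}$.

Let $x_0$ be a Lebesgue point of both $J$ and $e^{\lambda K}$. For small $\rho$ the maps $x\mapsto f(x_0+\rho x)$ satisfy \eqref{norm} with a common $I$. So \eqref{osceq} gives
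\[
\osc_{B(x_0,\rho/16)}f\leq C\mu(B(x_0,\rho))^{1/n}=O(\rho).
\]
By Stepanov's theorem, $f$ is differentiable almost everywhere.

It remains to prove property (N), and it suffices to do so in $\frac14\B$ assuming \eqref{norm}. Let $C_0$ be the constant in Lemma \ref{decay}. Since $\beta>n$, we can choose $P\geq3$ with
\[
C_0(3/P)^\beta\leq\tfrac12P^{-n}.
\]
Put $\alpha=1/(2nP)$. By Lemma \ref{malymartio}, it is enough to show that $\mathcal H^n(f(Z))=0$ for each of the countably many sets
\[
Z=\big\{x\in\tfrac14\B\colon\osc_{B(x,r)}f>r^\alpha\text{ for all }0<r<1/l\big\},\qquad l=2,3,\dots
\]

Let $Z_r$ be the open $r$-neighbourhood of $Z$, and let $x_1,\dots,x_{N(r)}$ be a maximal $r$-separated subset of $Z$. The balls $B(x_i,3r)$ have bounded overlap. For small $r$, \eqref{osceq} therefore gives
\begin{equation}\label{cover}
N(r)\,r^{n\alpha}\leq\sum_i\Big(\osc_{B(x_i,r)}f\Big)^n\leq C\log^n(1/r)\,\mu(Z_{3r}).
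\end{equation}
In particular $N(r)\leq r^{-2n\alpha}=r^{-1/P}$ for small $r$.

It follows that $Z_{r^P}$ is covered by at most $1/r$ balls of radius $2r^P$ centred in $Z$. For small $r$, Lemma \ref{decay} with $R=r/2$ gives
\[
\mu(Z_{r^P})\leq C_0\Big(\frac{\log(2/r^2)}{\log(1/(2r^P))}\Big)^\beta\mu(Z_r)\leq\tfrac12P^{-n}\mu(Z_r).
\]
Thus $\log^n(1/r)\mu(Z_r)$ is at least halved when $r$ is replaced by $r^P$. Consequently the right side of \eqref{cover} tends to zero along a sequence $r\to0$. The balls $B(x_i,r)$ cover $Z$, so $\mathcal H^n(f(Z))=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmmod}]
Apply \eqref{osceq} with $\beta=\lambda$ on finitely many balls covering the compact set. Sharpness is shown in Remark \ref{sharp}.
\end{proof}

\section{Counterexamples to continuity, differentiability and Lusin's condition}\label{secex}

As in \cite{HT}, we add coordinates to a radial mapping. The extra coordinates vary only in the radial direction, in which the mapping stretches least. They can then be added without changing the distortion at all, and this lets us reach the endpoint.

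Let $\omega_0=dy_1\wedge\dots\wedge dy_n$ on $\R^n\times\R^d$, put $t=\log(1/|x|)$, and consider
\begin{equation}\label{radial}
f(x)=\Big(\rho(t)\frac x{|x|},\,w(t)\Big),\qquad\rho>0,\quad\rho'=-\frac\rho k,\quad k(t)\geq2,\quad|w'|\leq\frac\rho2 .
\end{equation}
The differential stretches tangential vectors by $\rho/|x|$. The image of the radial unit vector is orthogonal to their images and has length $\sqrt{\rho'^2+|w'|^2}/|x|\leq\rho/|x|$. Hence
\[
|Df|=\frac\rho{|x|},\qquad\star f^*\omega_0=\frac{\rho^n}{k|x|^n},\qquad K_f=k .
\]

For $t\geq4$ define
\[
k_0=t-\sqrt t,\qquad\rho_0=(\sqrt t-1)^{-2},\qquad w_0=\log(\sqrt t-1).
\]
These functions satisfy the conditions in \eqref{radial}, because $w_0'=1/(2k_0)$ and $1\leq k_0\rho_0\leq2$. Moreover
\begin{equation}\label{ints}
\begin{gathered}
\int_{B(0,e^{-4})}e^{nk_0}\,dx=C\int_4^\infty e^{-n\sqrt t}\,dt<\infty,\\
\int_4^\infty\rho_0^n\,dt<\infty,\qquad\int_4^\infty\rho_0\,dt=\infty .
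\end{gathered}
\end{equation}

\begin{proof}[Proof of Theorem \ref{thmex}]
Normalize so that $\|\omega\|=1$, and choose orthonormal vectors $e_1,\dots,e_{n+1}$ with $\omega(e_1,\dots,e_n)=1$. In codimension one the comass equals the Euclidean norm, so $\omega$ restricts to $\omega_0$ on the span of these vectors. For (a) and (b) we may therefore assume that $\omega=\omega_0$ and $d=1$.

For (a), take $\rho=\rho_0$ and $w=\sin w_0$ on $B(0,e^{-4})$. By \eqref{ints}, $f\in W^{1,n}$ and $e^{nK_f}\in L^1$. The last coordinate oscillates between $-1$ and $1$ in every neighbourhood of the origin.

For (b) and (c) we iterate a local modification, in the manner of \cite{MM,KKM1,HT}. Call a map $h$ \emph{flat} at $x_0$ if $h(x)=h(x_0)+(\kappa(x-x_0),0)$ near $x_0$, for some $\kappa>0$. Given such a point, a vector $v\in\R^d\setminus\{0\}$ and a small radius $R=e^{-t_0}$, put
\[
\rho=\kappa R\,\frac{\rho_0}{\rho_0(t_0)},\qquad w(t)=\frac v{2|v|}\int_{t_0}^t\rho .
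\]
By \eqref{ints} there is $r=e^{-t_1}<R$ with $w(t_1)=v$. On the annulus $r\leq|x-x_0|\leq R$, replace $h$ by $h(x_0)$ plus the map \eqref{radial} evaluated at $x-x_0$. On the inner ball $B(x_0,r)$, replace it by
\[
h(x_0)+\big(\rho(t_1)(x-x_0)/r,\,v\big).
\]
The pieces agree on the two spheres, and the new map is flat in the inner ball. It differs from $h$ by at most $|v|+2\kappa R$. Its $n$-energy on $B(x_0,R)$ is at most $C(\kappa R)^nt_0$. Both this energy and the integral of $e^{nk_0}$ over the annulus tend to zero as $R\to0$.

Start with $f_0(x)=(x,0)$ on $\B$. Let $O_j$ be $\B$ minus the closed annuli used in the first $j$ steps, so that the map $f_j$ obtained after these steps is flat on $O_j$. At step $j$ we modify $f_{j-1}$ at finitely many points of $O_{j-1}$, using vectors of length at most $C2^{-j}$ and disjoint closed balls contained in $O_{j-1}$. We take the radii below $4^{-j}$ and so small that:
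\begin{itemize}
\item the balls have total measure at most $4^{-j}|\B|$;
\item $\sup|f_j-f_{j-1}|+\|Df_j-Df_{j-1}\|_{L^n}\leq C2^{-j}$;
\item the integral of $e^{nK_{f_j}}$ over the new annuli is at most $2^{-j}$.
\end{itemize}
Then $f_j$ converges uniformly and in $W^{1,n}$ to a map $f$, which equals $f_j$ on the annuli of step $j$. All the annuli are disjoint. Let $K_f=K_{f_j}$ on those of step $j$ and $K_f=1$ elsewhere. Every $f_j$ satisfies \eqref{dist} with this function, hence so does $f$, and $e^{nK_f}\in L^1(\B)$.

For (b), let the points of step $j$ form a $4^{-j}$-net of $O_{j-1}$, and take $v=2^{-j}$. The points $x$ lying in none of the balls form a set of measure at least $\frac23|\B|$. For such $x$ and every $j$, the ball $B(x,3\cdot4^{-j})$ contains an annulus on which $f$ oscillates by at least $2^{-j}$. So $f$ is not differentiable at $x$.

For (c), let $d=n$. At step $j$ choose $2^n$ points in each inner ball of step $j-1$ (in $\B$ if $j=1$), one for each $v\in\{\pm2^{-j}\}^n$. Every sequence $(v_j)$ of such vectors determines nested balls shrinking to a point. At that point the last $n$ coordinates of $f$ equal $\sum_jv_j$. These points form a null set $E$, and $f(E)$ projects orthogonally onto $[-1,1]^n$. Hence $\mathcal H^n(f(E))>0$.
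\end{proof}

\begin{proof}[Proof of Theorem \ref{thmex2}]
Write the points of $\R^{n+1}$ as $(y,z)\in\R^n\times\R$ and put $\xi=|y|^n$. Let $f$ be the map \eqref{radial} with $\rho=\rho_0$ and $w=w_0$, on a small ball $B$ about the origin. It belongs to $W^{1,n}$ and is unbounded near the origin. Its image lies on the tube $\xi=e^{-2nz}$. We construct a form whose comass is close to $\Lambda$ in most of the region inside the tube and close to $1$ on the tube.

Let $q\colon\R\to(0,\frac12]$ be smooth, constant for $z\leq0$ and equal to $e^{-2nz}$ for $z\geq1$. Let $\zeta\colon\R\to[0,1]$ be smooth, with $\zeta=0$ on $(-\infty,0]$ and $\zeta=1$ on $[1,\infty)$. Define
\[
\phi(\xi,z)=\xi+(\Lambda-1)\int_0^\xi\zeta\Big(\frac{q(z)-s}{q(z)^2}\Big)ds
\]
and
\[
\theta=\frac1{n|y|^n}\sum_{i=1}^n(-1)^{i-1}y_i\,dy_1\wedge\dots\wedge\widehat{dy_i}\wedge\dots\wedge dy_n .
\]
For $y\neq0$ we have $d\theta=0$, $d\xi\wedge\theta=\omega_0$ and $\|\theta\|=|y|^{1-n}/n$. Put
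\[
\omega=d(\phi\theta)=\phi_\xi\,\omega_0+\phi_z\,dz\wedge\theta .
\]

For $\xi\leq q/2$ we have $\phi=\Lambda\xi$ and $\omega=\Lambda\omega_0$, so $\omega$ is smooth and closed on all of $\R^{n+1}$. The $z$-derivative of the integrand in $\phi$ is $O(1/q)$ and is supported in an interval of length $q^2$. Hence $|\phi_z|\leq Cq$. Since $\phi_z=0$ for $\xi\leq q/2$, it follows that
\[
1\leq\phi_\xi\leq\|\omega\|\leq\phi_\xi+Cq^{1/n}\leq\Lambda+Cq^{1/n}.
\]
Thus $\omega$ is a bounded volume form. It is Lipschitz on each half-space $\{z\leq z_0\}$, and $q\to0$ as $z\to\infty$, so $\Lambda(\omega)\leq\Lambda$. On the tube $\xi=q$ we have $\phi_\xi=1$. Comparing the tube with the axis as $z\to\infty$ gives $\Lambda(\omega)=\Lambda$.

On the tube, $\phi=\Lambda\xi-c\xi^2$ with $c=(\Lambda-1)\int_0^1(1-\zeta)$. Therefore
\[
f^*\omega=(\Lambda-2c\rho_0^n)f^*\omega_0,\qquad\|\omega\|\circ f\leq1+C\rho_0 .
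\]
If $B$ is small enough, \eqref{dist} holds with
\[
K_f=\frac{(1+C\rho_0)k_0}{\Lambda-2c\rho_0^n}\leq\frac{k_0}\Lambda+C',
\]
where we used $k_0\rho_0\leq2$. By \eqref{ints}, $\exp(n\Lambda K_f)\in L^1(B)$.
\end{proof}

\begin{remark}\label{sharp}
Given $\lambda>0$, use \eqref{radial} near the origin with $k=nk_0/\lambda$ and $\rho=\rho_0^{\lambda/n}$. Then $e^{\lambda K_f}$ is integrable. If $\lambda>n$, the choice $w=\frac12\int_t^\infty\rho$ is comparable to $t^{1-\lambda/n}$, so the exponent in Theorem \ref{thmmod} is optimal.

For any $\lambda$, take $w=0$. Both integrals in \eqref{high} are then comparable to $\int^\infty t^{a-1-\lambda}\,dt$, so they diverge at $a=\lambda$. This is a variant of the standard radial example, see \cite{AGRS}. The classical map $x|x|^{1/K-1}$ shows that Theorem \ref{thmthree}(b) fails at $p=3K/(K-1)$.
\end{remark}

\end{document}
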